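# Intervals of left-orderable Dehn fillings from pseudo-Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boyer, Gordon and Hu showed that a discrete set of slopes on a knot manifold is detected by left-orders. Under their homological hypothesis, and given a pseudo-Anosov flow, we obtain explicit intervals of slopes whose Dehn fillings are themselves left-orderable. No orientability is assumed of the invariant foliations. It follows that every surgery of slope in $(-1,1)$ on a nontrivial fibred knot in $S^3$ has left-orderable fundamental group. So does every non-L-space surgery on a hyperbolic knot with a lens space surgery.

## 1. Introduction

A *knot manifold* is a compact, connected, orientable, irreducible 3-manifold $M$ whose boundary is an incompressible torus. We write $\lambda$ for its longitude, $g$ for its genus, $\Delta$ for the distance between slopes, and $M(\alpha)$ for a Dehn filling. Our homological hypothesis is that of [BGH1]:

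> **(H)** $b_1(M)=1$, $\lambda$ is null-homologous, and the torsion subgroup of $H_1(M)$ is a $\mathbb Z/2$-vector space.

Call a rational slope $\alpha$ *orderable* if $\pi_1(M(\alpha))$ has a nontrivial left-orderable quotient. The longitude is always orderable. We use the following facts.

* If $\alpha$ is orderable and $M(\alpha)$ is irreducible, then $\pi_1(M(\alpha))$ is left-orderable [BRW, Theorem 1.1].
* Orderable slopes are LO-detected, and the set of LO-detected slopes is closed. Gluing two knot manifolds so that LO-detected slopes match gives a left-orderable fundamental group. See [BC] and [BGH1, §6].

### Previous results

The left-order part of the main theorem of Boyer, Gordon and Hu reads as follows.

**Theorem** [BGH1, Theorem 1.3(2)]. *If $M$ satisfies (H), every slope whose distance from $\lambda$ divides $2g-1$ is LO-detected.*

These slopes accumulate only at $\lambda$, and nothing is asserted about their fillings. Taut foliations transverse to the filling core with zero Euler class do give orderable slopes, but only a nowhere dense set of them [Hu]. Representations into $\widetilde{SL}_2(\mathbb R)$ give intervals under hypotheses on the Alexander polynomial or the character variety [CuD, HZ, DR].

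For pseudo-Anosov mapping tori, the best results I know require the stable foliation of the monodromy to be **co-orientable**. If the monodromy preserves the co-orientation, Zung [Zu] shows that all slopes but one are orderable. If it reverses the co-orientation, Zhao [Zh] obtains an explicit interval. For a knot in $S^3$ with degeneracy slope $n>0$, his interval is $(-\infty,n/2)$.

### New results

A pseudo-Anosov flow on $M$, in the sense of [BGH2, §2], has a *degeneracy locus*. This consists of $d\ge1$ parallel curves on $\partial M$, of a slope $\delta$ called the *degeneracy slope*. If $M$ is hyperbolic and fibred, the suspension flow is an example, and then $\delta\neq\lambda$.

**Theorem A.** *Let $M$ satisfy (H) and carry a pseudo-Anosov flow with degeneracy slope $\delta$. If $\alpha\ne\lambda$ and*
$$\Delta(\alpha,\delta)>\Delta(\alpha,\lambda),$$
*then $\pi_1(M(\alpha))$ is left-orderable.*

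When $\delta\ne\lambda$, the inequality defines an open interval of slopes containing $\lambda$.

**Theorem B.** *Let $M$ be hyperbolic and fibred, and satisfy (H). Let $r:H_1(\partial M)\to\mathbb Z$ be the intersection number with the degeneracy locus of the suspension flow, signed so that $r(\lambda)>0$. Let $\omega:H_1(\partial M)\to\mathbb Z$ be any homomorphism with $\omega(\lambda)=2g-1$ and $\omega(\delta)\neq0$. If*
$$0<\omega(\alpha)/r(\alpha)<1,$$
*then $\pi_1(M(\alpha))$ is left-orderable.*

The slopes of Boyer, Gordon and Hu are exactly the kernels of the homomorphisms with $\omega(\lambda)=2g-1$. So in the setting of Theorem B, each of their slopes other than $\delta$ is an endpoint of an interval of left-orderable fillings.

**Theorem C.** *Let $M$ be any fibred knot manifold with $H_1(M)=\mathbb Z$, and choose $\mu$ with $\Delta(\mu,\lambda)=1$. There is a closed interval $J\subset\mathbb R$ of length at most $2$ such that $p\mu+q\lambda$ is orderable whenever $q/p\notin J$. Every slope outside the interior of $J$ is LO-detected.*

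In the coordinate $q/p$, the theorem of [BGH1] gives the discrete set $\frac1{2g-1}\mathbb Z$.

**Theorem D.** *Let $K\subset S^3$ be a nontrivial knot and let $s\in\mathbb Q$. Then $\pi_1(S^3_s(K))$ is left-orderable in each of the following cases.*

1. *$K$ is fibred and $|s|<1$.*
2. *$K$ is hyperbolic and fibred with degeneracy slope an integer $n>0$, and either $s<n/2$ or $s<2g-1<n$.*
3. *$K$ is hyperbolic, $K$ has a lens space surgery, and $S^3_s(K)$ is not an L-space.*

The trefoils show that the interval in (1) cannot be enlarged. Part (3) covers all hyperbolic Berge knots. Zhao [Zh, §1.2] leaves open the slopes in $(24,27)$ for the L-space knot $o9_{19364}$, which has $g=14$ and $n=48$. Part (2) settles them.

### Limits of the results

Theorems A–D are unconditional. To reach all knots one needs a supply of flows:

> **(GM)** Every hyperbolic knot exterior in $S^3$ carries a pseudo-Anosov flow with $\delta\ne\lambda$.

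This is what the Gabai–Mosher construction [Mo] provides when applied to Gabai's finite depth foliation [Ga1], which meets the boundary in longitudes. As far as I know, a complete proof of that construction has not appeared (see [LT]). I therefore state the next result conditionally.

**Theorem E.** *Assume (GM). Then $\pi_1(S^3_s(K))$ is left-orderable for every nontrivial knot $K$ and every rational $s$ with $|s|<1/2$.*

The taut foliation conjectures of [BGH1] are not addressed here.

### Method

The group of the filled manifold acts on the ideal circle of its flow, usually with nonzero Euler class. Calegari and Dunfield [CaD] modify such actions by *flipping*, and Boyer, Gordon and Hu [BGH2] by *recalibrating*, the cyclic order of the branches at a singular orbit. Zung [Zu] builds actions on $\mathbb R$ from flat line bundles over the orbit space.

We combine these ideas. We take a flat line bundle over the punctured orbit space and absorb its holonomy by linearly reordering the *lifted* branches at each puncture. The new order need not come from any cyclic order. This removes the coprimality conditions that recalibration requires.

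## 2. The circle action and its lifts

Let $M$ carry a pseudo-Anosov flow, and put $G=\pi_1(M)$ and $P=\pi_1(\partial M)$. Let $r:P\to\mathbb Z$ be the intersection number with the degeneracy locus, with a fixed choice of sign. In the fibred case we use the sign of Theorem B.

Let $\alpha\in P$ be primitive with $N:=r(\alpha)\ge2$, so that $N=d\,\Delta(\alpha,\delta)$. Put $Y=M(\alpha)$ and $\Gamma=\pi_1(Y)$. We use three standard facts; see also [BGH2, §§2–3].

* **(F1)** [Fr] The flow extends to a pseudo-Anosov flow on $Y$. The core $\gamma$ is a closed orbit with $N$ stable prongs. Its local stable leaf meets the boundary of a thin tube about $\gamma$ in the degeneracy locus.
* **(F2)** [FM] The orbit space $\mathcal O$ of the lifted flow is a plane, and $\mathrm{pr}:\widetilde Y\to\mathcal O$ is an $\mathbb R$-bundle. In particular $Y$ is irreducible and $\Gamma$ is infinite. The group $\Gamma$ acts on $\mathcal O$, preserving orientation and the stable and unstable foliations. Leaves are properly embedded and contain at most one singular point. A stable leaf and an unstable leaf meet at most once.
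* **(F3)** [Fe] The action extends to a closed disc $D=\mathcal O\cup\partial\mathcal O$. Each prong converges to a point of $\partial\mathcal O$, and distinct stable prongs at one point have distinct ideal points.

"Prong" will always mean stable prong. Let $V\subset\mathcal O$ be the closed discrete set of lifts of $\gamma$, and put $\mathcal O^\circ=\mathcal O\setminus V$. The group $G$ acts on the universal cover $\widehat{\mathcal O}$ of $\mathcal O^\circ$, and the deck group is $G_0=\ker(G\to\Gamma)$. The subgroup $P$ maps onto the stabiliser $P/\langle\alpha\rangle\cong\mathbb Z$ of a point $v_0\in V$.

Orient $\mathcal O$ so that $\alpha$ runs counterclockwise about $v_0$, and identify $\partial\mathcal O$ with $\mathbb R/\mathbb Z$ counterclockwise. At the lifted puncture fixed by $P$, the prongs of $v_0$ lift to rays $\ell_j\subset\widehat{\mathcal O}$, $j\in\mathbb Z$, indexed counterclockwise. For $\beta\in P$ we have $\beta\ell_j=\ell_{j+r(\beta)}$. Choose lifts $\xi_j\in\mathbb R$ of the corresponding ideal points so that $\xi_j<\xi_{j+1}$ and $\xi_{j+N}=\xi_j+1$.

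A *lift* is an action $\tilde\rho$ of $G$ on $\mathbb R$ covering its action on $\partial\mathcal O$. For $\beta\in P$, the map $\tilde\rho(\beta)$ shifts the sequence $(\xi_j)$ by an amount congruent to $r(\beta)$ modulo $N$. So a lift determines a homomorphism $\omega:P\to\mathbb Z$ by
$$\tilde\rho(\beta)\,\xi_j=\xi_{j+r(\beta)}-\omega(\beta).\tag{1}$$
Since $\alpha\in G_0$, the map $\tilde\rho(\alpha)$ is translation by $1-\omega(\alpha)$.

**Lemma 2.1.** *If $M$ satisfies (H), a lift exists. If $\omega$ comes from a lift, so does every homomorphism $P\to\mathbb Z$ that agrees with $\omega$ on $\lambda$.*

*Proof.* Consider the disc bundle $\mathbb D=(\widetilde Y\times D)/\Gamma$ over $Y$. Let $\nu$ be its bundle of open discs, and let $e$ be the Euler class of its circle bundle $\partial\mathbb D$.

Flowing in the second factor makes $(\widetilde Y\times\widetilde Y)/\Gamma\to\nu$ a principal $\mathbb R$-bundle, which is necessarily trivial. A neighbourhood of the diagonal in $(\widetilde Y\times\widetilde Y)/\Gamma$ is the tangent microbundle of $Y$. Hence $w_2(\nu)=w_2(Y)=0$, and $e$ is divisible by $2$.

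The group $H^2(M)$ is isomorphic to the torsion subgroup of $H_1(M)$, so it is killed by $2$. Thus $e|_M=0$ and a lift exists.

Multiplying a lift by a homomorphism $\phi:G\to\mathbb Z$, acting by translations, replaces $\omega$ by $\omega-\phi|_P$. Since $\lambda$ bounds a surface, every homomorphism $P\to\mathbb Z$ that kills $\lambda$ is such a restriction. ∎

**Lemma 2.2.** *In the setting of Theorem B, every lift has $\omega(\lambda)=2g-1$.*

*Proof.* Regard $M$ as the complement in $Y$ of a thin tube about $\gamma$. Let $\mathbb D^*$ be the complement in $\mathbb D$ of the section $y\mapsto[\tilde y,\mathrm{pr}(\tilde y)]$. The inclusion $\partial\mathbb D\subset\mathbb D^*$ is a fibre homotopy equivalence. The cover $(\widetilde M\times\mathbb R)/G\to\partial\mathbb D|_M$ therefore defines a class $\theta\in H^1(\mathbb D^*|_M;\mathbb Z)$ with value $1$ on a counterclockwise fibre loop.

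Over $\partial M$ the bundle $\mathbb D^*$ has the section $\zeta(y)=[\tilde y,v_0]$, where $\tilde y$ is a lift of $y$ to the tube about the orbit $v_0$. We claim that $\zeta^*\theta=\omega$. It suffices to check this on $\alpha$ and $\delta$.

* Along $\alpha$, the constant section at an ideal point has $\theta$-value $\omega(\alpha)-1$, the negative of the translation $\tilde\rho(\alpha)$. The points $v_0$ and $\mathrm{pr}(\tilde y)$ turn once counterclockwise about each other, so the value on $\zeta(\alpha)$ is larger by $1$. It equals $\omega(\alpha)$.
* Represent $\delta$ by a component of the degeneracy locus. Then $\mathrm{pr}(\tilde y)$ stays on one prong, and $\delta$ preserves every prong. Sliding $v_0$ out along a different prong homotopes $\zeta(\delta)$ in $\mathbb D^*$ to the constant section at some $\xi_j$. By (1), its $\theta$-value is $\tilde\rho(\delta)^{-1}\xi_j-\xi_j=\omega(\delta)$.

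Let $F$ be the fibre. It has connected boundary, by (H). Its lifts map to $\mathcal O$ by local homeomorphisms. These orient $F$ and identify $\mathbb D^*|_F$, up to fibre homotopy, with the unit tangent bundle of $F$.

The radial arcs of the fibre from $\partial F$ to $\gamma$ are transverse to one of the invariant foliations, so their lifts project injectively to $\mathcal O$. Sliding along them identifies $\zeta|_{\partial F}$ with the outward normal field. By Poincaré–Hopf, $\theta$ takes the value $\chi(F)$ on this field along the oriented boundary of $F$. That boundary runs clockwise about the puncture, so it equals $-\lambda$, because $r(\lambda)>0$. Hence $\omega(\lambda)=-\chi(F)=2g-1$. ∎

## 3. The ordering theorem

**Theorem 3.1.** *If some lift satisfies $0<\omega(\alpha)<N$ and $\omega(\delta)\ne0$, then $\Gamma$ is left-orderable.*

The automorphism group of a linearly ordered set is left-orderable. By [BRW] it therefore suffices to find a nontrivial order-preserving action of $\Gamma$ on such a set.

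Put $a=\omega(\alpha)$. If $a=1$, then $\tilde\rho$ descends to $\Gamma$, and it is nontrivial because $\tilde\rho(\delta)$ moves $\xi_0$. So assume $a\ge2$, and hence **$N\ge3$**. The points of $V$ are then singular and lie on distinct stable leaves.

### 3.1. Sectors

The stable leaf of $v\in V$ cuts $\mathcal O$ into $N$ open *sectors*. Two distinct sectors at $v$ are *adjacent* if they share a prong. Each sector $S$ faces an open arc $I_S\subset\partial\mathcal O$ between the ideal points of its two prongs.

For distinct $u,v\in V$, let $S_u(v)$ be the sector at $u$ that contains $v$. We make three definitions.

* A point $m\in V\setminus\{u,v\}$ *separates* $(u,v)$ if $S_m(u)\ne S_m(v)$.
* Such a point is a *bend* of $(u,v)$ if these two sectors are not adjacent.
* A pair with no bends is *straight*.

Let $[u,v]$ consist of $u$, $v$ and the separators of $(u,v)$, and put $[u,u]=\{u\}$. A *median* of $u,v,w$ is a point of $[u,v]\cap[v,w]\cap[w,u]$.

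**Lemma 3.2.** *Let $u\neq v$.*

1. *$\mathcal O\setminus S_u(v)\subset S_v(u)$.*
2. *Let $m$ separate $(u,v)$. Then $S_u(m)=S_u(v)$ and $S_v(m)=S_v(u)$. The other separators of $(u,v)$ are those of $(u,m)$ together with those of $(m,v)$. Each separates just one of these two pairs, and does so with the same two sectors as for $(u,v)$.*
3. *The separators of $(u,v)$ are linearly ordered by the rule that $m'$ precedes $m$ if $m'$ separates $(u,m)$.*

*Proof.* (1) The set $\mathcal O\setminus S_u(v)$ is connected, contains $u$, and misses the stable leaf of $v$.

(2) By (1), $v\in\mathcal O\setminus S_m(u)\subset S_u(m)$. This and its symmetric version prove the first assertion. Any $m'\notin\{u,v,m\}$ is separated by $m$ from $u$ or from $v$. By the first assertion, $S_{m'}(m)$ then equals $S_{m'}(u)$ or $S_{m'}(v)$. The rest follows.

(3) If $m'$ separates $(u,m)$, then $S_m(m')=S_m(u)$. If it separates $(m,v)$, then $S_m(m')=S_m(v)$. So exactly one of two distinct separators precedes the other. If $m'$ precedes $m$, then (1) gives $S_{m'}(u)\subsetneq S_m(u)$, so there are no cycles. ∎

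**Lemma 3.3.** *For a compact set $X\subset\mathcal O$, only finitely many $v\in V$ have two distinct prongs meeting $X$. In particular, each pair has finitely many bends.*

*Proof.* Cover $X$ by finitely many product rectangles of the two foliations, and choose an unstable side of each. Discard the finitely many $v$ that lie in these rectangles. If two prongs of a remaining $v$ meet $X$, they meet two chosen sides $\tau,\tau'$. By (F2) these sides lie in different unstable leaves, so they are disjoint.

Suppose three points of $V$ do this for the same $\tau,\tau'$. The three stable arcs from $\tau$ to $\tau'$ through these points are disjoint and meet $\tau\cup\tau'$ only at their ends. With subarcs of $\tau$ and $\tau'$ they form a theta-graph. So one of the three points lies inside a Jordan curve made of the other two arcs and subarcs of $\tau,\tau'$.

A third prong at that point is properly embedded, so it must cross this curve. But it cannot meet the other two stable leaves, and its own leaf cannot meet $\tau$ or $\tau'$ a second time. This contradiction proves the first claim.

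For the second, fix a path from $u$ to $v$ with interior in $\mathcal O^\circ$. It meets two prongs of every bend. ∎

### 3.2. A flat bundle

Let
$$E=(\widehat{\mathcal O}\times\mathbb R)/G_0\longrightarrow\mathcal O^\circ,$$
where $G_0$ acts on $\mathbb R$ through $\tilde\rho$, by integer translations. This is a flat bundle on which $\Gamma$ acts. Each fibre is an oriented line covering $\partial\mathcal O$, and parallel transport covers the identity of $\partial\mathcal O$. The holonomy group is abelian. Hence a loop with winding number zero about every point of $V$ has trivial holonomy.

For a sector $S$ at $v$, parallel transport identifies the fibres over the points of $S$ near $v$ with a single line $E_S$. If $S$ and $S'$ are adjacent, crossing their common prong near $v$ identifies $E_S$ with $E_{S'}$.

By a *path from $u$ to $v$* we now mean one that has interior in $\mathcal O^\circ$, leaves $u$ inside $S_u(v)$, and reaches $v$ inside $S_v(u)$. Such a path $c$ transports $E_{S_u(v)}$ to $E_{S_v(u)}$.

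For $m\in V$, index the lifted sectors in the universal cover of $\mathcal O\setminus\{m\}$ counterclockwise by $\mathbb Z$. Let $n_m(c)$ be the change of index along a lift of $c$, omitting the endpoint $m$ if $m\in\{u,v\}$. Call $c$ *direct* if $|n_m(c)|\le1$ for every $m$. A direct path has $n_m(c)=0$ unless $m$ separates $(u,v)$, since otherwise $N$ divides $n_m(c)$.

**Lemma 3.4.**

1. *If $(u,v)$ is straight, direct paths from $u$ to $v$ exist, and all give the same transport $t_{uv}$. Moreover $t_{vu}=t_{uv}^{-1}$.*
2. *If $(u,v)$ is straight and $m$ separates it, then $t_{uv}$ is the composite of $t_{um}$, the crossing from $S_m(u)$ to $S_m(v)$, and $t_{mv}$.*
3. *If $u,v,w$ are pairwise straight and have no median, then $t_{wu}t_{vw}t_{uv}$ is the identity.*

*Proof.* (1) Take any path $c$ from $u$ to $v$. By Lemma 3.3, $|n_m(c)|\le1$ for all but finitely many $m$. By straightness, $n_m(c)\equiv0$ or $\pm1\pmod N$ for every $m$. Inserting a loop around $m$ changes $n_m$ by $\pm N$ and changes no other $n_{m'}$. So finitely many insertions make $c$ direct.

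Since $N\ge3$, any two direct paths have the same numbers $n_m$. They therefore differ by a loop whose winding numbers all vanish. Finally, the reverse of a direct path is direct.

(2) By Lemma 3.2, the pairs $(u,m)$ and $(m,v)$ are straight. Join direct paths for them by a short arc across the common prong at $m$. The result has $n_m=\pm1$. At any other point of $V$, at most one of the two paths contributes. So the result is direct.

(3) None of the three points separates the other two. So three direct paths close up, inside the sectors at $u,v,w$, to a loop in $\mathcal O^\circ$. For each $m$, the sum of the three numbers $n_m$ is $N$ times the winding number about $m$. At least one summand is zero, because $m$ is not a median. The sum thus has absolute value at most $2<N$, and it vanishes. ∎

### 3.3. The order at one puncture

For a sector $S$, let $A_S$ be the set of lifts of the arc $I_S$ to the line $E_S$. It is a bi-infinite sequence of open intervals. Let $W_v$ be the disjoint union of the sets $A_S$ over the $N$ sectors at $v$.

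The next lemma is where the hypotheses on $\omega$ enter.

**Lemma 3.5.** *There is a $\Gamma$-invariant family of linear orders on the sets $W_v$, each of order type $\mathbb Z$, with the following property. For adjacent sectors $S,S'$ at $v$, the order on $A_S\sqcup A_{S'}$ is the left-to-right order in $E_S=E_{S'}$. Moreover, the stabiliser of $v$ acts on $W_v$ nontrivially.*

*Proof.* Near the lifted puncture over $v_0$, the region between $\ell_j$ and $\ell_{j+1}$ covers part of a sector $S_j$ and gives a chart $E_{S_j}\cong\mathbb R$. For $i\equiv j\pmod N$, write $(j,i)\in A_{S_j}$ for the interval $(\xi_i,\xi_{i+1})$ in this chart. By (1), an element $\beta\in P$ acts by
$$\beta(j,i)=\bigl(j+r(\beta),\ i+r(\beta)-N\omega(\beta)\bigr).$$
The set $W_{v_0}$ consists of these symbols modulo the action of $\alpha$.

Define the *height*
$$h(j,i)=i+(a-1)j.$$
The element $\beta$ adds the constant $a\,r(\beta)-N\omega(\beta)$ to $h$. This constant is $0$ for $\beta=\alpha$, so $h$ is well defined on $W_{v_0}$. It is $-N\omega(\delta)\ne0$ for $\beta=\delta$. Hence the infinite cyclic stabiliser of $v_0$ permutes the level sets of $h$ freely.

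Each level set is finite, since it contains at most one interval from each sector. Order one level set in each orbit arbitrarily, and carry these orders around by the stabiliser. Now order $W_{v_0}$ first by height and then by the order within each level set. This is an invariant order of type $\mathbb Z$.

In $E_{S_j}=E_{S_{j+1}}$ the intervals occur from left to right as
$$\dots,\ (j,i),\ (j+1,i+1),\ (j,i+N),\ \dots$$
The successive height differences are alternately $a$ and $N-a$, and both are positive. So the required property holds at $v_0$. Use $\Gamma$ to carry the order to the other $W_v$. ∎

Insert one new point between each two consecutive elements of $W_v$. Let $C_v$ be the set of new points, and let $L_v=W_v\sqcup C_v$ be the resulting ordered set. The group $\Gamma$ acts nontrivially on
$$\Omega=\bigsqcup_{v\in V}C_v.$$
It remains to construct an invariant linear order on $\Omega$.

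### 3.4. Comparing different punctures

Let $S$ be a sector at $v$, and let $x\in L_v\setminus A_S$. In $L_v$, the element $x$ lies between two consecutive elements of $A_S$. Let $[x]_S\subset E_S$ be the closed interval between those two open intervals. It is a lift of the arc $\partial\mathcal O\setminus I_S$. By Lemma 3.5,
$$x\subset[x]_S\quad\text{whenever }x\in A_{S'}\text{ and }S'\text{ is adjacent to }S.\tag{2}$$

Suppose $(u,v)$ is straight. By Lemma 3.2(1), the interior of $\partial\mathcal O\setminus I_{S_u(v)}$ lies in $I_{S_v(u)}$. So $t_{uv}$ carries the interior of $[x]_{S_u(v)}$ into a unique element of $A_{S_v(u)}$. Calling that element $\Phi_{uv}(x)$ defines a map
$$\Phi_{uv}:L_u\setminus A_{S_u(v)}\longrightarrow A_{S_v(u)}\subset L_v.$$

If $m$ separates the straight pair $(u,v)$, then
$$\Phi_{uv}=\Phi_{mv}\circ\Phi_{um}.\tag{3}$$
To see this, identify the lines involved, as Lemma 3.4(2) allows. Then (2) gives
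$$\operatorname{int}[x]_{S_u(v)}\subset\Phi_{um}(x)\subset\operatorname{int}[\Phi_{um}(x)]_{S_m(v)}\subset\Phi_{mv}\Phi_{um}(x).$$

For an arbitrary pair $u\neq v$, choose a finite set of separators that contains all the bends. List it in order, with the endpoints added, as a *chain* $u=m_0,m_1,\dots,m_k=v$. By Lemma 3.2, consecutive pairs are straight and each intermediate point separates its neighbours. So we may define
$$\Phi_{uv}=\Phi_{m_{k-1}m_k}\circ\dots\circ\Phi_{m_0m_1}.$$
By (3), inserting another separator does not change this map. It is therefore independent of the chain.

For $x\in C_u$, define its *position* $\pi_v(x)\in L_v$ by $\pi_u(x)=x$ and $\pi_v(x)=\Phi_{uv}(x)$ for $v\ne u$.

**Lemma 3.6.** *Let $x\in C_u$ and $y\in C_v$ be distinct. For $m\in[u,v]$ we have $\pi_m(x)\ne\pi_m(y)$, and the order of these two elements in $L_m$ does not depend on $m$.*

*Proof.* We may assume $u\ne v$. At a separator, the two positions belong to different sectors. At an endpoint, exactly one of them lies in $C_m$. So they are distinct.

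Take a chain containing $m$, and let $u',v'$ be consecutive points of it. Put $x'=\pi_{u'}(x)$ and $y'=\pi_{v'}(y)$. Then $\pi_{v'}(x)=\Phi_{u'v'}(x')$ and $\pi_{u'}(y)=\Phi_{v'u'}(y')$.

Identify $E_{S_{u'}(v')}$ with $E_{S_{v'}(u')}$ by $t_{u'v'}$. In this line consider the intervals
$$b=[x']_{S_{u'}(v')},\qquad b'=[y']_{S_{v'}(u')}.$$
The open interval $\pi_{u'}(y)$ is disjoint from $b$ and contains the interior of $b'$. By the definition of $b$, we have $x'<\pi_{u'}(y)$ in $L_{u'}$ exactly when $b$ lies to the left of that open interval. This happens exactly when $b$ lies to the left of $b'$.

By symmetry, the same condition is equivalent to $\pi_{v'}(x)<y'$ in $L_{v'}$. So the order is constant along the chain. ∎

For distinct $x\in C_u$ and $y\in C_v$, define
$$x\prec y\iff\pi_m(x)<\pi_m(y)\text{ for some, equivalently every, }m\in[u,v].$$
This relation is $\Gamma$-invariant, and exactly one of $x\prec y$ and $y\prec x$ holds.

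**Lemma 3.7.** *The relation $\prec$ is transitive.*

*Proof.* We show that distinct elements $x\in C_u$, $y\in C_v$, $z\in C_w$ never form a 3-cycle. We use induction on the total number of bends of the three pairs.

*Case 1: there is a median $m$.* All three comparisons can be made in the linearly ordered set $L_m$, so there is no cycle.

In the remaining cases there is no median. Then $u,v,w$ are distinct, none separates the other two, and no point of $V$ has them in three different sectors.

*Case 2: some pair has a bend $m$.* After relabelling, $S_m(v)=S_m(w)$, and $m$ is a bend of both $(u,v)$ and $(u,w)$. Let $x'\in C_m$ be the element of $L_m$ immediately above $\pi_m(x)$.

The positions $\pi_m(y)$ and $\pi_m(z)$ lie in $W_m\setminus\{\pi_m(x)\}$. So each compares with $x'$ as it does with $\pi_m(x)$. Comparing at $m$ gives
$$x\prec y\iff x'\prec y,\qquad x\prec z\iff x'\prec z.$$
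By Lemma 3.2(2), the triple $(m,v,w)$ has fewer bends than $(u,v,w)$. By induction $x',y,z$ do not form a cycle, so neither do $x,y,z$.

*Case 3: all three pairs are straight.* By Lemma 3.4(3), the three transports identify the lines $E_{S_u(v)}$, $E_{S_v(w)}$ and $E_{S_w(u)}$ consistently with one line. By the proof of Lemma 3.6, the intervals $[x]_{S_u(v)}$, $[y]_{S_v(w)}$ and $[z]_{S_w(u)}$ have disjoint interiors in that line, and $\prec$ is their left-to-right order. So there is no cycle. ∎

Thus $\Gamma$ acts nontrivially on the linearly ordered set $(\Omega,\prec)$. This proves Theorem 3.1. ∎

## 4. Proofs of the main theorems

### Proof of Theorem A

Put $p=\Delta(\alpha,\lambda)\ge1$. The hypothesis gives $\delta\ne\lambda$ and $N\ge d(p+1)\geq 2$. Orient $\alpha$ so that $r(\alpha)=N$.

By Lemma 2.1, lifts realise a family $\omega_k=\omega_0+k\phi$, $k\in\mathbb Z$, where $\phi$ is the intersection number with $\lambda$. The values $\omega_k(\alpha)$ run through a residue class modulo $p$. Since $\phi(\delta)\ne0$, at most one $k$ has $\omega_k(\delta)=0$.

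If $d\ge2$, then $N-1\ge2p$. So at least two values of $k$ give $0<\omega_k(\alpha)<N$, and one of them has $\omega_k(\delta)\ne0$.

If $d=1$, then $N-1\ge p$, so some $k$ gives $0<\omega_k(\alpha)<N$. Here $r$ is surjective with kernel $\langle\delta\rangle$. If $\omega_k(\delta)$ were $0$, then $\omega_k$ would be an integer multiple of $r$, and $N$ would divide $\omega_k(\alpha)$. That is impossible.

In both cases Theorem 3.1 applies. ∎

### Proof of Theorem B

Orient $\alpha$ so that $N=r(\alpha)>0$. Then $0<\omega(\alpha)<N$, so $N\ge2$. By Lemmas 2.1 and 2.2, the given $\omega$ comes from a lift. Apply Theorem 3.1. ∎

### Satellites

Let $H_1(M)=\mathbb Z$, and write $M=X\cup_TM'$, where $T$ is an essential torus and $\partial M\subset X$. The torus $T$ splits the homology sphere $M(\mu)$ into integer homology solid tori $M'$ and $X(\mu)$. Let $\lambda'$ and $\mu'$ be their respective longitudes. These form a basis of $H_1(T)$.

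The group $H_1(X)$ is free on $\mu$ and $\lambda'$. With suitable orientations, $\mu'=w\mu$ and $\lambda=w\lambda'$ in $H_1(X)$, where $w$ is the winding number.

**Lemma 4.1.** *Suppose $w\ne0$. If the slope $\alpha'$ of $p\mu'+qw^2\lambda'$ is orderable for $M'$, then $\alpha=p\mu+q\lambda$ is orderable for $M$.*

*Proof.* A countable left-orderable group acts faithfully on $\mathbb R$, preserving orientation. So $\pi_1(M')$ has a nontrivial such action that kills $\alpha'$.

Define $f:H_1(X(\alpha))\to\mathbb Z$ by $f(\mu)=qw$ and $f(\lambda')=-p$. Its restriction to $\pi_1(T)$ has kernel $\langle\alpha'\rangle$ and image $k\mathbb Z$ for some $k>0$. So each $\beta\in\pi_1(T)$ acts as $\psi^{f(\beta)/k}$ for a single homeomorphism $\psi$.

The map $\psi$ has a $k$-th root $\eta$, because it is conjugate to a translation on each component of the complement of its fixed set. Let $\beta\in\pi_1(X(\alpha))$ act as $\eta^{f(\beta)}$. The two actions agree on $\pi_1(T)$. By van Kampen's theorem they define a nontrivial action of $\pi_1(M(\alpha))$ on $\mathbb R$. ∎

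If $M$ is toroidal, we can choose $T$ so that $M'$ is atoroidal, and hence hyperbolic or Seifert fibred. If $M$ is also fibred, $T$ can be made transverse to the fibres. Then $M'$ is fibred and $w\ne0$.

### Proof of Theorem C

*Suppose $M$ is hyperbolic.* Write $\delta=p_0\mu+q_0\lambda$, where $p_0\ne0$. The inequality of Theorem A reads
$$|q/p-q_0/p_0|>1/|p_0|.$$
So we may take $J$ of length $2/|p_0|$.

*Suppose $M$ is Seifert fibred.* Its L-space filling slopes form an interval, possibly empty or a point, that does not contain $\lambda$ [RR]. By [BGH1, Theorem 1.3(1)], no slope with $q/p\in\mathbb Z$ lies in the interior of this interval. So the interval is contained in some $J=[k,k+1]$.

The base orbifold is a disc, so the fibre filling is a connected sum of lens spaces and hence an L-space. Every filling outside $J$ is therefore a Seifert fibred non-L-space. Its fundamental group is left-orderable by [BGW].

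*Otherwise*, write $M=X\cup M'$ as above, and let $J'$ be the interval for $M'$. By Lemma 4.1 we may take $J=J'/w^2$.

The detection statement follows because the set of LO-detected slopes is closed. ∎

### Proof of Theorem D

Since $S^3$ carries no pseudo-Anosov flow, (F1) gives $d\,\Delta(\mu,\delta)\le1$ for any flow on a knot exterior in $S^3$. So either $\delta=\mu$, or $d=1$ and $\delta$ is an integer slope $n$. Together with the longitude, Theorem A then gives these orderable slopes:
$$|s|<1\ \text{ if }\delta=\mu,\qquad s<n/2\ \text{ if }n>0,\qquad s>n/2\ \text{ if }n<0.\tag{4}$$

**(1)** For a hyperbolic fibred knot, $\delta=\mu$ or $|n|\ge2$ [Ga3, Theorem 8.8; KR]. So all slopes in $(-1,1)$ are orderable by (4). The same holds for torus knots, because these surgeries are Seifert fibred non-L-spaces [BGW, OS].

For a fibred satellite, $M'$ is the exterior of a hyperbolic fibred knot or a torus knot. Lemma 4.1 applies because $|s/w^2|<1$.

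Finally, all these surgeries are irreducible, by [GL] for non-integral slopes and by [Ga1] for $s=0$. So their fundamental groups are left-orderable.

**(2)** The case $s<n/2$ is Theorem A, together with [Ga1] for $s=0$. For the other case, note that $r(p\mu+q\lambda)=nq-p$, and take
$$\omega(p\mu+q\lambda)=(2g-1)q-p.$$
Then $\omega(\delta)=2g-1-n\ne0$. For $s<2g-1<n$ we have
$$\frac{\omega(\alpha)}{r(\alpha)}=\frac{2g-1-s}{n-s}\in(0,1).$$
Apply Theorem B.

**(3)** After mirroring, the lens space slope is a positive integer $m$ [CGLS]. The knot is fibred [Ni], and its degeneracy slope is a positive integer $n$ [SS, Lemma 3.4]. Its non-L-space surgeries are exactly those with $s<2g-1$ [OS].

A lens space carries no pseudo-Anosov flow, so $|m-n|\le1$ by (F1). Greene [Gr] proved that
$$2g-1\le m-\sqrt{3m+1},$$
and the right side is at most $m-2$. Hence $n\ge m-1>2g-1$, and (2) applies. ∎

### Proof of Theorem E

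As in Theorem D(1), it suffices to show that the slopes with $0<|s|<1/2$ are orderable. For hyperbolic knots, (GM) excludes $n=0$, so this follows from (4). Torus knots were treated above. For a satellite, choose $M'$ atoroidal. If $w\ne0$, apply Lemma 4.1.

Suppose $w=0$. The slope $\alpha$ is non-integral, so $X(\alpha)$ is irreducible with incompressible boundary [Ga2, Sc]. Its longitude is $\mu'$, which is LO-detected in $M'$ by [BGH1, Theorem 1.3(2)]. The gluing theorem of [BC] then shows that $\pi_1(M(\alpha))$ is left-orderable. ∎

## References

* [BC] S. Boyer, A. Clay, *Order-detection of slopes on the boundaries of knot manifolds*, arXiv:2206.00848.
* [BGH1] S. Boyer, C. Gordon, Y. Hu, *Slope detection and toroidal 3-manifolds*, arXiv:2106.14378.
* [BGH2] S. Boyer, C. Gordon, Y. Hu, *Recalibrating ℝ-order trees and Homeo₊(S¹)-representations of link groups*, arXiv:2306.10357.
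* [BGW] S. Boyer, C. Gordon, L. Watson, *On L-spaces and left-orderable fundamental groups*, Math. Ann. 356 (2013).
* [BRW] S. Boyer, D. Rolfsen, B. Wiest, *Orderable 3-manifold groups*, Ann. Inst. Fourier 55 (2005).
* [CaD] D. Calegari, N. Dunfield, *Laminations and groups of homeomorphisms of the circle*, Invent. Math. 152 (2003).
* [CGLS] M. Culler, C. Gordon, J. Luecke, P. Shalen, *Dehn surgery on knots*, Ann. of Math. 125 (1987).
* [CuD] M. Culler, N. Dunfield, *Orderability and Dehn filling*, Geom. Topol. 22 (2018).
* [DR] N. Dunfield, J. Rasmussen, *A unified Casson–Lin invariant for the real forms of SL(2)*, arXiv:2209.03382.
* [Fe] S. Fenley, *Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry*, Geom. Topol. 16 (2012).
* [FM] S. Fenley, L. Mosher, *Quasigeodesic flows in hyperbolic 3-manifolds*, Topology 40 (2001).
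* [Fr] D. Fried, *Transitive Anosov flows and pseudo-Anosov maps*, Topology 22 (1983).
* [Ga1] D. Gabai, *Foliations and the topology of 3-manifolds III*, J. Differential Geom. 26 (1987).
* [Ga2] D. Gabai, *Surgery on knots in solid tori*, Topology 28 (1989).
* [Ga3] D. Gabai, *Problems in foliations and laminations*, in Geometric Topology (Athens, GA, 1993), AMS/IP, 1997.
* [GL] C. Gordon, J. Luecke, *Only integral Dehn surgeries can yield reducible manifolds*, Math. Proc. Cambridge Philos. Soc. 102 (1987).
* [Gr] J. Greene, *L-space surgeries, genus bounds, and the cabling conjecture*, J. Differential Geom. 100 (2015).
* [Hu] Y. Hu, *Euler class of taut foliations and Dehn filling*, Comm. Anal. Geom. 31 (2023).
* [HZ] C. Herald, X. Zhang, *A note on orderability and Dehn filling*, Proc. Amer. Math. Soc. 147 (2019).
* [KR] W. Kazez, R. Roberts, *Fractional Dehn twists in knot theory and contact topology*, Algebr. Geom. Topol. 13 (2013).
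* [LT] M. Landry, C. C. Tsang, *Endperiodic maps, splitting sequences, and branched surfaces*, arXiv:2304.14481.
* [Mo] L. Mosher, *Laminations and flows transverse to finite depth foliations*, preprint, 1996.
* [Ni] Y. Ni, *Knot Floer homology detects fibred knots*, Invent. Math. 170 (2007).
* [OS] P. Ozsváth, Z. Szabó, *Knot Floer homology and rational surgeries*, Algebr. Geom. Topol. 11 (2011).
* [RR] J. Rasmussen, S. Rasmussen, *Floer simple manifolds and L-space intervals*, Adv. Math. 322 (2017).
* [Sc] M. Scharlemann, *Producing reducible 3-manifolds by surgery on a knot*, Topology 29 (1990).
* [SS] M. Schmalian, S. Sivek, *Lens space surgeries on knots of small genus*, arXiv:2609.39260.
* [Zh] B. Zhao, *Left-orderability in Dehn fillings of pseudo-Anosov mapping tori*, arXiv:2604.04629.
* [Zu] J. Zung, *Taut foliations, left-orderings, and pseudo-Anosov mapping tori*, Geom. Topol. 28 (2024).
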